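# Roundness of planar Gaussian level lines enclosing large area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a smooth isotropic Gaussian field in the plane, conditioned so that one of its level lines, at a fixed non-zero height, surrounds the origin and encloses an area of at least $\pi T^2$. We prove that this event has probability $\exp\{-2\pi\tau T+O(T^{1-c})\}$, and that the conditioned line typically lies within distance $T^{1-c}$ of a circle of radius $T$. The constant $\tau$ is the exponential decay rate of subcritical connections, whose existence we also establish. We deduce the exact logarithmic tail of the area of a bounded supercritical component, and show that such a component is round. No positivity of correlations is assumed. The results cover the Bargmann–Fock field, as well as fields whose correlations decay as slowly as $|x|^{-\alpha}$ with $\alpha>1$. This threshold cannot be lowered.

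## 1 Introduction

This paper determines how unlikely it is that a level line of a planar Gaussian field encloses a large area, and what shape the line then takes. Let $W$ be white noise on $\mathbb R^2$, and let $f=q*W$, where $q$ is a smooth radial function. We assume that, for some $\alpha\in(1,2]$,
$$|\partial^\nu q(x)|\le C(1+|x|)^{-1-\alpha/2}\quad\text{for }|\nu|\le4,\tag{1}$$
$$|\hat q(\xi)|^2\ge c|\xi|^{\alpha-2}\quad\text{for almost every }|\xi|\le c.\tag{2}$$
The covariance $q*q$ may change sign.

With $\alpha=2$, these conditions hold for every radial Schwartz function of non-zero integral. An example is the Bargmann–Fock field, whose covariance is $e^{-|x|^2/2}$. With $1<\alpha<2$, they hold for the Cauchy field, whose covariance is $(1+|x|^2)^{-\alpha/2}$. Indeed, its spectral density is a multiple of $|\xi|^{\alpha/2-1}K_{1-\alpha/2}(|\xi|)$, where $K$ is the modified Bessel function. The $j$-th derivatives of the square root of this density are $O(|\xi|^{\alpha/2-1-j})$ at zero and exponentially small at infinity, so that a dyadic decomposition in $\xi$ gives (1).

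Fix a level $\ell>0$; negative levels follow by symmetry. Almost surely $\ell$ is a regular value of $f$. By [10], the components of $\{f\ge\ell\}$, which we call *islands*, are all bounded, while $\{f<\ell\}$ has an unbounded component. The components of $\{f=\ell\}$ are thus $C^2$ Jordan curves, which we call *level loops*. We write $\mathrm{enc}(\Gamma)$ for the compact region bounded by a loop $\Gamma$, and $|\cdot|$ for area. The closed disk of radius $R$ about $x$ is $B(x,R)$, and $B(R)=B(0,R)$. For $\lambda>0$, set
$$a_\lambda(R)=\mathbb P\big(\{f\ge\lambda\}\text{ contains a path from }B(1)\text{ to }\partial B(R)\big).$$
Let $A_T$ be the event that some level loop $\Gamma$ surrounds the origin and satisfies $|\mathrm{enc}(\Gamma)|\ge\pi T^2$.

**Theorem 1.** *There exist $\tau=\tau(\ell)\in(0,\infty)$ and $c>0$ such that, as $T\to\infty$,*
$$\log a_\ell(T)=-\tau T+O(T^{1-c}),\qquad \log\mathbb P(A_T)=-2\pi\tau T+O(T^{1-c}).$$
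*For large $T$, the following has conditional probability at least $1-e^{-\sqrt T}$ given $A_T$: every loop that realizes $A_T$ is within Hausdorff distance $T^{1-c}$ of a circle of radius $T$.*

What does this say about the bounded components of the percolating phase? Let $\mathcal C$ be the component of $\{f<\ell\}$ that contains the origin, with $\mathcal C=\emptyset$ if $f(0)\ge\ell$. Let $\theta>0$ be the probability that $\mathcal C$ is unbounded. Let $D_T$ be the event that $\mathcal C$ is bounded and $|\mathcal C|\ge\theta\pi T^2$.

**Theorem 2.** *With $\tau$ as in Theorem 1, there exists $c>0$ such that, as $v\to\infty$,*
$$\log\mathbb P\big(\mathcal C\text{ is bounded and }|\mathcal C|\ge v\big)=-2\tau\sqrt{\pi v/\theta}+O(v^{1/2-c}).$$
*For large $T$, with conditional probability at least $1-e^{-\sqrt T}$ given $D_T$, the outer boundary of $\mathcal C$ is within Hausdorff distance $T^{1-c}$ of a circle of radius $T$.*

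Theorem 1 also gives the size of the largest features in a large window.

**Corollary 1.** *Let $\Delta_R$ be the largest diameter of a component of $\{f\ge\ell\}\cap B(R)$, and let $M_R$ be the largest area enclosed by a level loop contained in $B(R)$. Then, in probability,*
$$\frac{\Delta_R}{\log R}\to\frac2\tau,\qquad \frac{M_R}{(\log R)^2}\to\frac1{\pi\tau^2}.$$

**An outline of the proof.** We compare a loop with a polygon whose sides have a length $m$ slightly smaller than $T$. Propositions 1 and 2 show that $\log\mathbb P(A_T)$ is close to $(2\pi T/m)\log a_\ell(m)$. This holds for a whole range of $m$, which forces $\tau$ to exist. It also shows that the conditioned loop has little excess length, and Bonnesen's inequality then makes the loop round.

The FKG and BK inequalities are not available, so we replace $f$ by a field with finite range of dependence. Because $\alpha>1$, this range can be taken much smaller than $m$, at the price of changing the level by a negative power of $T$.

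The main difficulty is to undo that change. Raising the field on a whole disk of radius $T$ would cost far more than $A_T$ itself. Lemma 6 shows, however, that all long paths above a positive level are covered by a sparse family of squares of many sizes. In Lemma 7 we raise the field on these squares alone. A second random shift joins up the sides of the polygon in the lower bound.

**Remark.** The constants $c,C>0$ may change from line to line. They may depend on $q$ and on fixed levels and exponents, but not on $T$, which is always taken to be large. A quantity is *negligible* if it is at most $\exp\{-T^{1+c}\}$. We write $p\preceq p'$ if $p$ exceeds $\exp\{T^{1-c}\}\,p'$ by at most a negligible amount. This relation is transitive. We work on a complete probability space, so that the event that an excursion set contains a path from a given Borel family is measurable.

### 1.1 Comparisons with earlier work

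The shape of a large droplet is described by the Wulff construction. In the plane, this was proved for Bernoulli percolation by Alexander, Chayes and Chayes [2], and for the low-temperature Ising model by Dobrushin, Kotecký and Shlosman [7]. Theorem 2 is the counterpart for smooth Gaussian fields of the main results of [2]. Alexander [1] treated dependent lattice models under hypotheses that include positive association and ratio weak mixing. These hypotheses do not hold here: the covariance may be negative, and the Bargmann–Fock field is determined by its restriction to any disk.

For Gaussian fields, exponential decay of $a_\ell$ was proved for the Bargmann–Fock field in [14], and for a class of positively correlated fields with integrable covariance in [12]. The closest earlier work is that of Muirhead and Severo [11]. For the Cauchy field with $1<\alpha<2$, they prove that $-\log a_\ell(R)$ has order $R$ and that $\Delta_R$ has order $\log R$. They also raise the problem of large bounded components in the supercritical phase [11, Section 1.2.4]. To our knowledge, the existence of $\tau$, the area asymptotics and the limit shape were not known even for the Bargmann–Fock field.

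For Cauchy fields with $\alpha\le1$, it is shown in [11] that $\log a_\ell(R)=o(R)$. Theorem 1 therefore fails in that range, where costs are governed by capacity rather than length. See [16] and [6] for holes and disconnection in strongly correlated models. We have not optimized our exponent $c$, and the lattice results of [1] suggest that it is far from sharp.

Several ingredients of the proof have precedents. Truncation of $q$, combined with a Cameron–Martin change of level, is used in [12]. Sequences of truncations appear in [15], and multiscale proofs of exponential decay in [13] and [11]. The tree in Proposition 2 is modelled on the skeletons of Campanino, Ioffe and Velenik [5]. Hammond and Peres [8] combine a regular-polygon lower bound with Bonnesen's inequality to study a Brownian loop, and we use the same combination.

The only percolation result that we assume is due to Muirhead, Rivera and Vanneuville [10, Remark 1.2 and Theorems 1.3 and 1.7]. It applies to any centred stationary isotropic planar Gaussian field whose covariance is $C^8$ and decays polynomially, and whose spectral support contains an open disk. It states that, for each $\lambda>0$, the set $\{f\le\lambda\}$ almost surely has an unbounded component, the set $\{f\ge\lambda\}$ almost surely has none, and
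$$\mathbb P\big(\{f\ge\lambda\}\text{ crosses }[0,R]\times[0,4R]\text{ from left to right}\big)\to0\quad\text{as }R\to\infty.\tag{3}$$

## 2 Understanding the cost of a long level line

### 2.1 The macroscopic profile of a loop

Write $E^s$ for the closed $s$-neighbourhood of a set $E$. We measure the length of a $C^1$ Jordan curve $\Gamma$ at scale $s$ by
$$\Lambda_s(\Gamma)=\frac{|\Gamma^s|}{2s}.$$
We use the Brunn–Minkowski inequality, Crofton's formula, and Bonnesen's inequality [4]. The last states that a planar convex body of perimeter $P$, area $A$, inradius $R_{\rm in}$ and circumradius $R_{\rm out}$ satisfies $\pi^2(R_{\rm out}-R_{\rm in})^2\le P^2-4\pi A$.

**Lemma 1.** *Suppose that $0<s\le T$ and $|\mathrm{enc}(\Gamma)|\ge\pi T^2$.*

*(a) We have $\Lambda_s(\Gamma)\ge2\pi T$.*

*(b) There are absolute constants $c_0,C_0$ with the following property. If $\Lambda_s(\Gamma)\le2\pi T+u$, where $s\le u\le c_0T$, then $\Gamma$ is within Hausdorff distance $C_0\sqrt{Tu}$ of a circle of radius $T$.*

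**Proof.** Let $\Omega=\mathrm{enc}(\Gamma)$ have area $\pi\rho^2$, and set $\Omega_-=\{x\in\Omega:d(x,\Gamma)>s\}$. Since $\Omega_-+B(s)\subseteq\Omega$, the Brunn–Minkowski inequality gives
$$|\Omega^s|\ge\pi(\rho+s)^2,\qquad|\Omega_-|\le\pi(\rho-s)^2.$$
As $\Gamma^s=\Omega^s\setminus\Omega_-$, we find that $\Lambda_s(\Gamma)\ge2\pi\rho$. This proves (a).

In case (b), it follows that $2\pi\rho\le2\pi T+u$, and that
$$|\Omega^s|-|\Omega|=|\Gamma^s|+|\Omega_-|-\pi\rho^2\le s(2\pi T+7u).$$
Let $P$ be the perimeter of the convex hull of $\Omega$. A line that meets this hull meets the connected set $\Omega$. It therefore meets $\{d(\cdot,\Omega)=t\}$ at least twice, for each $t>0$. By the Crofton and coarea formulas, $sP\le|\Omega^s|-|\Omega|$, so that $P\le2\pi T+7u$. Bonnesen's inequality now provides a point $z$ such that, with $w=C\sqrt{Tu}\ge u$,
$$B(z,T-w)\subseteq\mathrm{conv}(\Omega)\subseteq B(z,T+w).$$

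It remains to exclude deep inward excursions of $\Gamma$. We have
$$|B(z,T-w)\setminus\Omega_-|\le P^2/(4\pi)-|\Omega|+|\Gamma^s|\le CTu.$$
Hence there is $t_0\in[T-2w,T-w]$ such that all but a length $Cw$ of $\partial B(z,t_0)$ lies in $\Omega_-$. The outward radial ray from a point of $\partial B(z,t_0)\cap\Omega_-$ first hits $\Gamma$ after a distance exceeding $s$. It thus spends a length of at least $2s$ in $\Gamma^s$. Integrating in polar coordinates,
$$|\Gamma^s\setminus B(z,t_0)|\ge2s(2\pi t_0-Cw),\qquad\text{so that}\qquad|\Gamma^s\cap B(z,t_0)|\le Csw.$$

Suppose that $\Gamma$ has a point at distance $t_0-h$ from $z$, where $h>s$. Since $\Gamma$ also leaves $B(z,t_0)$, each circle about $z$ with radius in $[t_0-h+s,t_0]$ contains an arc of length $2s$ in $\Gamma^s$. Thus $2s(h-s)\le Csw$, and $h\le Cw$. So $\Gamma$ lies in the annulus about $z$ with radii $T\pm Cw$. If $c_0$ is small, this annulus has area less than $\pi T^2$, so $\Gamma$ surrounds its inner disk. This proves (b). $\Box$

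### 2.2 Tools for the proof

Let $\chi$ be a smooth radial function, equal to one on $B(1/4)$ and supported in $B(1/2)$. For $r\ge1$, set $q_r=q\,\chi(\cdot/r)$ and $f_r=q_r*W$. The field $f_r$ is isotropic, and its restrictions to sets at mutual distance at least $r$ are independent.

We use the Gaussian concentration inequality [9]. If a functional $Y$ of $W$ changes by at most $L\|u\|_2$ when $u\in L^2$ is added to $W$, then $\mathbb P(|Y-\mathbb EY|>t)\le2e^{-t^2/(2L^2)}$. For a continuous function $g$ and a Borel set $U$, write
$$\|g\|_U^2=\int_U\sup_{B(x,2)}g^2\,dx.$$
Set $\beta=(1+\alpha)/2$.

**Lemma 2.** *(a) For $r,R\ge1$ and $t>0$,*
$$\mathbb P\Big(\sup_{B(R)}|f-f_r|>t\Big)\le CR^2\exp\{-ct^2r^\alpha\}.$$

*(b) Let $p$ be $q$ or $q_r$. For Borel sets $D$ and $U$, and for $u\in L^2$,*
$$\mathbb E\|p*(W1_D)\|_U^2\le C|U|,\qquad\|p*u\|_U^2\le C\,S\,\|u\|_2^2.$$
*Here we may take $S=1$ if $U$ lies in a strip of width one, and $S=R^{2-\beta}$ if $U$ lies in a disk of radius $R\ge1$.*

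**Proof.** Sobolev's inequality gives $\sup_{B(x,2)}g^2\le C\sum_{|\nu|\le2}\int_{B(x,2)}|\partial^\nu g|^2$.

By (1), the field $f-f_r$ and its derivatives of order at most two have variance at most $Cr^{-\alpha}$. The supremum of $|f-f_r|$ on a disk of radius two thus has mean and Lipschitz constant at most $Cr^{-\alpha/2}$. Concentration and a union bound give (a).

The first bound in (b) also follows from Sobolev's inequality. For the second, note that $|\partial^\nu p|\le C\omega$, where $\omega(x)=(1+|x|)^{-1-\beta/2}$, and that $\omega*\omega(x)\le C(1+|x|)^{-\beta}$. Let $U'$ be the $2$-neighbourhood of $U$. By Schur's test, the operator $u\mapsto1_{U'}(\omega*u)$ has squared norm at most $C\sup_x\int_{U'}(1+|x-y|)^{-\beta}dy$. This is at most $CS$, because $1<\beta<2$. $\Box$

The Cameron–Martin space of $f$ is $H=\{q*u:u\in L^2\}$, and $\|h\|_H^2$ is a constant multiple of $\int|\hat h|^2/|\hat q|^2$. Fix a Schwartz function $\psi\ge0$ such that $\psi\ge1$ on $B(5)$ and $\hat\psi$ is supported in the disk where (2) holds.

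**Lemma 3.** *(a) Let $t\ge1$, and let $(x_i)$ be a finite family of points, at most ten of which lie in any disk of radius $t$. Then*
$$\Big\|\sum_ij_i\,\psi\big((\cdot-x_i)/t\big)\Big\|_H^2\le Ct^\alpha\sum_ij_i^2.$$

*(b) Let $h\in H$. The laws of $f$ and $f+h$ are at total variation distance at most $\|h\|_H$. If $N$ is a standard normal variable, then, for any event $A$ and any $t>0$,*
$$\mathbb P(f+h\in A)\le e^{t\|h\|_H}\,\mathbb P(f\in A)+\mathbb P(N>t-\|h\|_H).$$

*(c) Fix $\kappa>0$. Let $\mathcal H\subset H$ be a deterministic set of at most $\exp\{T^{1-\kappa}\}$ functions, each of norm at most $T^{1/2-\kappa}$. Then, uniformly in $A$,*
$$\mathbb P(f+h\in A\text{ for some }h\in\mathcal H)\preceq\mathbb P(f\in A).$$

**Proof.** The sum in (a) has squared $L^2$-norm at most $Ct^2\sum j_i^2$. By (2), we have $|\hat q|^2\ge ct^{2-\alpha}$ on the support of its Fourier transform. This gives (a).

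By the Cameron–Martin theorem [3], the law of $f+h$ has density $\exp\{X-\|h\|_H^2/2\}$ with respect to that of $f$. Here $X$ is normal with variance $\|h\|_H^2$. Its mean is zero under the law of $f$, and $\|h\|_H^2$ under that of $f+h$. This gives the total variation bound. Splitting according to whether $X\le t\|h\|_H$ gives the rest of (b).

For (c), take $t=T^{1/2+\kappa/2}$ in (b) and sum over $\mathcal H$. $\Box$

We next describe a cover of all the long paths above a given level.

**Definition 1.** Fix a level $\lambda>0$ and a base scale $b\ge1$, and set $b_k=2^kb$. A *$k$-square* is a closed square of the grid $b_k\mathbb Z^2$.

- A $0$-square $Q$ is *bad* if $\{f_b\ge\lambda/2\}$ contains a path from $Q$ to a point at distance $b$ from $Q$.
- For $k\ge1$, a $k$-square $Q$ is *bad* if $\sup_Q|f_{b_k}-f_{b_{k-1}}|>\lambda/(4k^2)$.

Let $p_k$ be the probability that a given $k$-square is bad. Let $Q^*$ be the square concentric with $Q$ whose side is seven times as long.

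**Lemma 4.** *(a) Almost surely, every path in $\{f\ge\lambda\}$ of diameter at least $10b$ is covered by the squares $Q^*$ with $Q$ bad.*

*(b) Any $n$ distinct $k$-squares are all bad with probability at most $p_k^{n/25}$.*

*(c) We have $p_0\to0$ as $b\to\infty$. If $b$ is large, then $p_k\le\exp\{-cb_k^\alpha/k^4\}$ for every $k\ge1$.*

**Proof.** By Lemma 2(a), $f_{b_k}\to f$ locally uniformly, almost surely. Let $x$ lie on the path, and let $Q_0$ be a $0$-square containing $x$. Some subpath joins $x$ to a point at distance $b$ from $Q_0$, without leaving $B(x,3b)$. If $Q_0$ is not bad, this subpath contains a point $y$ with $f_b(y)<\lambda/2$. Then
$$\sum_{k\ge1}(f_{b_k}-f_{b_{k-1}})(y)>\lambda/2>\sum_{k\ge1}\lambda/(4k^2).$$
So $y$ lies in a bad square $Q$, and $x\in Q^*$. This proves (a).

Whether a $k$-square is bad is determined by $W$ within distance $3b_k/2$ of it. Distinct $k$-squares whose grid coordinates agree modulo five are therefore independent. This gives (b).

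The bound for $k\ge1$ in (c) follows from Lemma 2(a). Suppose that a $0$-square is bad, and that $|f-f_b|\le\lambda/4$ on its $b$-neighbourhood. Then $\{f\ge\lambda/4\}$ crosses one of four rectangles of size $b/2\times2b$ in the short direction. Hence $p_0\to0$, by (3) and Lemma 2(a). $\Box$

Some crude bounds are needed first. The upper one is known for many fields [11, 12], and we include a proof under our hypotheses.

**Lemma 5.** *For each $\lambda>0$ and all $R\ge2$,*
$$\exp\{-CR(\log R)^2\}\le a_\lambda(R)\le Ce^{-cR}.$$

**Proof.** With probability at least $1/2$, we have $f\ge-C\log R$ on $[0,R]\times\{0\}$. In that case $f+h\ge\lambda$ on this segment, where
$$h=(\lambda+C\log R)\sum_{0\le i\le R}\psi(\cdot-(i,0)).$$
By Lemma 3(a), $\|h\|_H^2\le CR(\log R)^2$. The lower bound follows from Lemma 3(b) with $t=\|h\|_H+1$.

For the upper bound, take $b$ large and $R\ge11b$. By Lemma 4(c), almost surely only finitely many bad squares have $Q^*\cap B(R)\ne\emptyset$. By Lemma 4(a), a connection from $B(1)$ to $\partial B(R)$ then yields distinct bad squares $Q_1,\dots,Q_n$, of orders $k_1,\dots,k_n$, with the following properties: $Q_1^*$ meets $B(1)$, consecutive $Q_i^*$ intersect, and $10b\sum_i2^{k_i}\ge R-1$.

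Given the orders, there are at most $\prod_i(C4^{k_i})$ such sequences of squares. Set $w_k=1/(2(k+1)^2)$, so that $\sum_kw_k<1$. A sequence with $n_k$ squares of order $k$ is entirely bad with probability at most
$$\min_kp_k^{n_k/25}\le\prod_kp_k^{w_kn_k/25}.$$
It follows that
$$a_\lambda(R)\le e^{-(R-1)/(10b)}\sum_{n\ge1}\Big(\sum_{k\ge0}C4^ke^{2^k}p_k^{w_k/25}\Big)^n.$$
Since $\alpha>1$, Lemma 4(c) shows that the inner sum tends to zero as $b\to\infty$. We fix $b$ so that it is at most $1/2$. $\Box$

A loop that surrounds the origin and visits $x$ also visits a point at distance at least $|x|$ from $x$. Summing over lattice points, we deduce that
$$\mathbb P\big(\text{some level loop surrounds }0\text{ and has a point with }|x|\ge R\big)\le Ce^{-cR}.\tag{4}$$

**Lemma 6.** *Fix $\lambda>0$ and $\epsilon\in(0,1/10)$, and take $b=T^\epsilon$. Let $N_k$ be the number of bad $k$-squares $Q$ such that $Q^*$ meets $B(T^2)$. Outside an event of negligible probability,*
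$$N_0b\le T^{1+\epsilon/2}\qquad\text{and}\qquad N_kb_k^\alpha\le T^{1+\epsilon/2}\quad\text{for all }k\ge1.\tag{5}$$

**Proof.** Lemmas 2(a) and 5 give $p_0\le\bar p_0:=e^{-cb}$. For $k\ge1$, let $\bar p_k=\exp\{-cb_k^\alpha/k^4\}$. There are at most $CT^4$ relevant squares of each order. By Lemma 4, for every integer $n\ge1$,
$$\mathbb P(N_k\ge n)\le(CT^4)^n\,\bar p_k^{\,n/25}\le\bar p_k^{\,n/50}.$$
Thus the first bound in (5) fails with probability at most $\exp\{-cT^{1+\epsilon/2}\}$. The bound of order $k\ge1$ fails with probability at most
$$\exp\big\{-ck^{-4}\max(T^{1+\epsilon/2},b_k^\alpha)\big\}.$$
The sum over $k$ is negligible, as one sees by treating $2^k\le T^2$ and $2^k>T^2$ separately. $\Box$

Since $1<\alpha\le2$, the bounds (5) imply that
$$\sum_kN_kb_k\le CT^{1+\epsilon/2},\qquad\max_kN_kb_k^\alpha\le T^{1+3\epsilon/2},\qquad N_k=0\ \text{ if }\ b_k>T^{(1+\epsilon/2)/\alpha}.\tag{6}$$
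We can now show that a small change of level has little effect, even on events of exponentially small probability.

**Lemma 7.** *Fix $\lambda,\zeta>0$. Let $\mathcal P$ be a Borel family of paths in $B(T^2)$, each of diameter at least $\sqrt T$. Let $E_\mu$ be the event that $\{f\ge\mu\}$ contains a path of $\mathcal P$. Then, uniformly in $\mathcal P$,*
$$\mathbb P(E_{\lambda-T^{-\zeta}})\preceq\mathbb P(E_{\lambda+T^{-\zeta}}).$$

**Proof.** Apply Lemma 6 at level $\lambda/2$, with $\epsilon=\min(\zeta/2,1/20)$. On the event (5), set
$$h=2T^{-\zeta}\sum_k\sum_Q\psi\big((\cdot-x_Q)/b_k\big).$$
The inner sum is over the bad $k$-squares counted by $N_k$, and $x_Q$ is the centre of $Q$. We have $h\ge2T^{-\zeta}$ on each of the corresponding squares $Q^*$. By Lemma 4(a), a path of $\mathcal P$ on which $f\ge\lambda-T^{-\zeta}$ therefore satisfies $f+h\ge\lambda+T^{-\zeta}$.

By (6), only $O(\log T)$ orders occur. Lemma 3(a) then gives
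$$\|h\|_H\le CT^{-\zeta}(\log T)\,T^{1/2+3\epsilon/4}\le T^{1/2-\epsilon}.$$
Also by (6), at most $CT^{1-\epsilon/2}$ squares occur. The function $h$ thus ranges over a deterministic set of size at most $\exp\{CT^{1-\epsilon/2}\log T\}$. Lemma 3(c) completes the proof. $\Box$

### 2.3 Comparison with a polygon

From now on, we set
$$\eta=\frac{\alpha-1}{100},\qquad\delta=T^{-\eta},\qquad r=\lceil T^{1-4\eta}\rceil,\qquad s=T^{1-\eta/2},\qquad\Lambda=\Lambda_s.$$
Let $G$ be the event that $|f-f_r|\le\delta$ on $B(2T^2)$. Since $\alpha(1-4\eta)-2\eta>1$, Lemma 2(a) shows that $\mathbb P(G^c)$ is negligible.

Call an integer $m$ *admissible* if $T^{1-2\eta}\le m\le T^{1-\eta}$, and write
$$\sigma(m)=-m^{-1}\log a_\ell(m).$$
By Lemma 5, $c\le\sigma(m)\le C(\log T)^2$. Negligible quantities are therefore much smaller than $e^{-10\sigma(m)T}$, and we absorb them without comment. The estimates below are uniform over admissible $m$.

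Let $O_\lambda$ be the event that $\{f\ge\lambda\}$ contains a closed path that lies in the annulus $\{T\le|x|\le T+5T^{1-\eta}\}$ and winds once about the origin.

**Proposition 1.** *For admissible $m$, we have $\mathbb P(O_\ell)\ge\exp\{-2\pi\sigma(m)T-T^{1-c}\}$.*

**Proof.** *Step 1: one side of the polygon.* Cover $\partial B(m)$ by at most $7m$ unit disks centred on it. By isotropy and the bound on $\mathbb P(G^c)$, with probability at least $a_\ell(m)/(8m)$,
$$\{f_r\ge\ell-\delta\}\cap B(m)\text{ contains a path from }B(1)\text{ to }B((m,0),1).\tag{7}$$

We will trim this path at places where the noise is moderate. Set $M=mT^{-\eta/2}$. Call an integer $t$ *calm* if both of the fields $g=q_r*(W1_{\{x_1>t\}})$ and $g=q_r*(W1_{\{x_1<t\}})$ satisfy
$$\|g\|^2_{[t-r,t+r]\times[y,y+1]}\le M\quad\text{for all integers }|y|\le m.$$
Since $r=o(M)$, Lemma 2(b) and concentration show that $t$ fails to be calm with probability at most $e^{-cM}$. Calmness of $t$ is determined by $W$ on $\{|x_1-t|<2r\}$.

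Let $J=\lfloor T^\eta\rfloor$. By independence, the probability that none of $4r,8r,\dots,4Jr$ is calm is at most $\exp\{-cmT^{\eta/2}\}$. This is much smaller than $a_\ell(m)/m$. The same applies to $m-4r,\dots,m-4Jr$. Note that $4Jr\le CmT^{-\eta}$.

Take $t$ from the first list, $t'$ from the second, and integers $y,y'\in[-m,m]$. Define
$$\Pi=[t,t']\times[-2m,2m],\qquad\Pi'=[t+r,t'-r]\times[-m,m],\qquad F=q_r*(W1_\Pi),$$
$$V=\big((-\infty,t+r]\times[y,y+1]\big)\cup\big([t'-r,\infty)\times[y',y'+1]\big).$$
Consider the following two conditions.

1. The set $\{F\ge\ell-\delta\}$ contains a path in $\Pi'$ from $\{t+r\}\times[y,y+1]$ to $\{t'-r\}\times[y',y'+1]$.
2. We have $\|F\|_V^2\le2M$.

Since $F=f_r$ on $\Pi'$, the event (7) implies the first condition for some $y,y'$. Near each half of $V$, the field $F$ agrees with one of the fields in the definition of calmness. It also vanishes at distance greater than $r/2$ from $\Pi$. So the second condition holds if $t$ and $t'$ are calm. By the pigeonhole principle, we may fix deterministic $t,t',y,y'$ such that both conditions hold with probability at least $a_\ell(m)T^{-4}$.

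*Step 2: arranging the sides.* Let $n$ be the largest even integer with $n\le2\pi T/m$. Let $\Sigma$ be the closed upward sector with apex $o=(m/2,-T-2m)$, vertical axis, and angle $2\pi/n$. Its half-width at height $x_2$ is $(T+2m+x_2)\tan(\pi/n)$. It follows that $\Sigma$ contains the $2r$-neighbourhood of $\Pi$, and that its half-width is at most $m/2+Cm^2/T$ when $|x_2|\le m+1$.

Let $\mathcal Q_0$ be the set of unit lattice squares that lie in $V$ and meet $\Sigma$. It has at most $CmT^{-\eta}$ elements.

The reflections in the two sides of $\Sigma$ generate a group of $n$ isometries $\phi$, and the sectors $\phi\Sigma$ tile the plane. Set
$$F_\phi=q_r*(W1_{\phi\Pi}),\qquad F_*=f_r-\sum_\phi F_\phi.$$
These $n+1$ fields are independent, and each $F_\phi\circ\phi$ has the law of $F$. Let $\mathcal Q$ consist of all the images of the squares of $\mathcal Q_0$, and let $U$ be their union. There are at most $CT^{1-\eta}$ of these squares, and almost every point lies in at most two of them.

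By Lemma 2(b), we have $\|F_*\|_U^2\le CT^{1-\eta}$ with probability at least $1/2$. Let $E$ be the event that this bound holds, that each $F_\phi\circ\phi$ satisfies conditions 1 and 2, and that $G$ occurs. Then
$$\mathbb P(E)\ge\tfrac12\big(a_\ell(m)T^{-4}\big)^n-\mathbb P(G^c)\ge\exp\{-2\pi\sigma(m)T-T^{1-c}\}.\tag{8}$$

*Step 3: closing the gaps.* Suppose that $E$ occurs. On $\phi\Pi'$ we have $f_r=F_\phi$, so that $f\ge\ell-2\delta$ on each of the $n$ paths given by condition 1. On the squares of $\phi\mathcal Q_0$ we have $f_r=F_\phi+F_*$. Hence
$$\sum_{Q\in\mathcal Q}\sup_Qf^2\le C(nM+T^{1-\eta})\le CT^{1-\eta/2}.$$
Set $j_Q=\lceil\ell+\sup_Q|f|\rceil$, which is at most $T$, and let $h=\sum_{Q\in\mathcal Q}j_Q\,\psi(\cdot-x_Q)$. By Lemma 3(a), $\|h\|_H^2\le CT^{1-\eta/2}$. There are at most $\exp\{CT^{1-\eta}\log T\}$ possibilities for $h$. Moreover, $f+h\ge\ell-2\delta$ on $U$ and on the $n$ paths.

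Mark the point at height $y+1/2$ on the left side of $\Sigma$, and the point at height $y'+1/2$ on the right side. Segments in $U\cap\Sigma$ join these points to the ends of the path in $\Pi'$. Do the same in each sector, using the images of the marked points. Each marked point is fixed by the reflection in its side, so the extended paths in adjacent sectors meet. Together they form a closed path that winds once about $o$, at a distance from $o$ between $T$ and $T+5m$.

By Lemma 3(c) and stationarity, $\mathbb P(E)\preceq\mathbb P(O_{\ell-2\delta})$. By Lemma 7 with $\zeta=\eta/2$, we have $\mathbb P(O_{\ell-2\delta})\preceq\mathbb P(O_\ell)$. The proposition now follows from (8). $\Box$

**Proposition 2.** *For admissible $m$ and for $L\in[T,10T]$,*
$$\mathbb P\big(\text{some level loop }\Gamma\text{ surrounds }0\text{ and has }\Lambda(\Gamma)\ge L\big)\le\exp\{-\sigma(m)L+T^{1-c}\}.$$

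**Proof.** By (4), we may assume that $\Gamma\subset B(T^2)$. We may also assume that $G$ occurs, so that $f_r\ge\ell-\delta$ on $\Gamma$.

Given lattice points $x_1,x_2,\dots$, let $V_i$ be the union of the open disks of radius $m+r$ about $x_1,\dots,x_{i-1}$. Let $E_i$ be the event that $\{f_r\ge\ell-\delta\}$ contains a path in $B(x_i,m)\setminus V_i$ from $B(x_i,1)$ to $\partial B(x_i,m)$. The regions $B(x_i,m)\setminus V_i$ are at mutual distance at least $r$. For a deterministic sequence of points, the events $E_i$ are therefore independent. They satisfy
$$\mathbb P(E_i)\le a_{\ell-2\delta}(m)+\mathbb P(G^c)\le\exp\{-\sigma(m)m+m^{1-c}\}.\tag{9}$$
The second inequality uses Lemma 7, with $m$ in place of $T$ and $\zeta=\eta/2$, and the lower bound in Lemma 5.

We now extract such a sequence from $\Gamma$. Let $x_1$ be a lattice point within distance one of $\Gamma$. Suppose that $x_1,\dots,x_{i-1}$ have been chosen, and that some point of $\Gamma$ is at distance greater than $3m$ from all of them. Follow $\Gamma$ from this point until it first reaches the closure of $V_i$. Let $x_i$ be a lattice point within distance one of the place reached. The same arc, traced backwards, shows that $E_i$ occurs.

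The distance from $x_i$ to the nearest earlier point lies between $m$ and $m+r+1$. The construction thus stops, after $N$ steps say, and then $\Gamma\subset\bigcup_{i\le N}B(x_i,3m)$. If $N\ge2$, the event $E_1$ occurs as well.

Since $|B(x,\rho)\setminus B(x',\rho)|\le2\rho|x-x'|$, we have
$$|\Gamma^s|\le\pi(s+3m)^2+2(s+3m)(m+r+1)N.$$
Now $m/s\le T^{-\eta/2}$ and $(r+1)/m\le CT^{-2\eta}$. So $\Lambda(\Gamma)\ge L$ implies that $N\ge N':=\lceil(L-Cs)/m\rceil$. There are at most $(CT^4)^{N'}$ choices for the first $N'$ points. By (9), the probability in question exceeds
$$\big(CT^4\exp\{-\sigma(m)m+m^{1-c}\}\big)^{N'}$$
by at most a negligible amount. This gives the stated bound. $\Box$

## 3 Proofs of Theorems 1 and 2

**Proof of Theorem 1.** On $O_\ell$, the closed path lies in an island whose outer boundary is a level loop enclosing $B(T)$. Thus $O_\ell\subseteq A_T$, up to a null set. By Lemma 1(a), a loop realizing $A_T$ has $\Lambda\ge2\pi T$. Propositions 1 and 2 therefore give
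$$\big|\log\mathbb P(A_T)+2\pi\sigma(m)T\big|\le T^{1-c}\quad\text{for every admissible }m.\tag{10}$$

Given a large integer $m$, take $T=m^{1/(1-2\eta)}$. Every integer $m'\in[m,2m]$ is then admissible, so that (10) gives $|\sigma(m)-\sigma(m')|\le m^{-c}$. Summing over dyadic scales, we find that $\sigma(m)$ has a finite limit $\tau$, and that $\sigma(m)=\tau+O(m^{-c})$. By Lemma 5, $\tau>0$. The formula for $a_\ell(T)$ follows by monotonicity, and that for $\mathbb P(A_T)$ follows from (10).

Using the two propositions and Lemma 7, we may now fix $c_1\in(0,\eta)$ such that
$$e^{-2\pi\tau T-T^{1-c_1}}\le\mathbb P(O_\ell)\le\mathbb P(O_{\ell-2\delta})\le e^{-2\pi\tau T+T^{1-c_1}},\tag{11}$$
and such that, for $L\in[T,10T]$,
$$\mathbb P\big(\text{some level loop surrounding }0\text{ has }\Lambda\ge L\big)\le e^{-\tau L+T^{1-c_1}}.\tag{12}$$

Take $u=T^{1-c_1/2}$. Given $A_T$, the conditional probability that some loop surrounding the origin has $\Lambda\ge2\pi T+u$ is at most $\exp\{-\tau u+2T^{1-c_1}\}\le e^{-\sqrt T}$. If there is no such loop, Lemma 1(b) shows that each loop realizing $A_T$ is within distance $C_0T^{1-c_1/4}$ of a circle of radius $T$. $\Box$

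For Theorem 2, we need to know that changing the density of the percolating phase costs more than building a loop. Set $\epsilon=c_1/20$ and $b=T^\epsilon$. Let $Z$ be the set of points $x$ that are joined to $\partial B(x,10b)$ by a path in $\{f<\ell\}$.

**Lemma 8.** *Let $D$ be a Borel set of diameter at most $2T$. Outside an event whose probability is negligible, uniformly in $D$,*
$$\big|\,|Z\cap D|-\theta|D|\,\big|\le T^{-\eta/2}|D|+T^{2-2\eta}.$$

**Proof.** Let $X(x)$ be the infimum, over paths in $B(x,10b)$ from $x$ to $\partial B(x,10b)$, of the maximum of $f$ on the path. Then $Z=\{X<\ell\}$. Choose $\delta^{-1}$-Lipschitz functions $\varphi_\pm$ such that
$$1_{(-\infty,\ell-\delta)}\le\varphi_-\le1_{(-\infty,\ell)}\le\varphi_+\le1_{(-\infty,\ell+\delta)}.$$
Setting $Y_\pm=\int_D\varphi_\pm(X(x))\,dx$, we have $Y_-\le|Z\cap D|\le Y_+$.

By (4), $0\le\mathbb P(X(0)<\ell)-\theta\le Ce^{-cb}$. Subtracting $2\delta\psi(\cdot/(2b))$ from $f$ lowers $X(0)$ by at least $2\delta$. By Lemma 3, this changes the law of $f$ by at most $C\delta b$ in total variation. Hence $\mathbb P(\ell-\delta\le X(0)<\ell+\delta)\le C\delta b$, and
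$$\big|\mathbb EY_\pm-\theta|D|\big|\le T^{-\eta/2}|D|.$$

Let $D'$ be the $(10b+2)$-neighbourhood of $D$. Adding $u$ to $W$ changes $Y_\pm$ by at most
$$\delta^{-1}\int_D\sup_{B(x,10b)}|q*u|\,dx\le C\delta^{-1}|D|^{1/2}\,b\,\|q*u\|_{D'}\le C\delta^{-1}b\,T^{2-\beta/2}\|u\|_2,$$
by the Cauchy–Schwarz inequality and Lemma 2(b). By concentration,
$$\mathbb P\big(|Y_\pm-\mathbb EY_\pm|>T^{2-2\eta}\big)\le2\exp\{-cT^{\beta-6\eta-2\epsilon}\}.$$
This is negligible, since $\beta=1+50\eta$. $\Box$

**Proof of Theorem 2.** We begin with the lower bound. Set $d=T^{1-c_1/2}$. Let $E$ be the event that $\{f\ge\ell\}\cap B(T-r)$ contains a path of diameter at least $d$.

On $O_\ell\cap E\cap G$, the analogues of $O_\ell$ and $E$ both occur for the field $f_r$ at level $\ell-\delta$. These two events are independent. On $G$, each implies the corresponding event for $f$ at level $\ell-2\delta$. By (11), and by Lemma 5 at level $\ell/2$,
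$$\mathbb P(O_\ell\cap E)\le CT^2e^{-cd}\,e^{-2\pi\tau T+T^{1-c_1}}\le\tfrac13\mathbb P(O_\ell).$$
Thus, with probability at least $\frac12\mathbb P(O_\ell)$, the following three statements hold:

- the event $O_\ell\setminus E$ occurs;
- the bounds (5) hold at level $\lambda=\ell$;
- the conclusion of Lemma 8 holds for $D=B(T-r-d)$.

Suppose that they do. Since $E$ fails, each island that meets $D$ has diameter at most $2d$. There are finitely many such islands. Filling in their holes gives closed Jordan domains, any two of which are nested or disjoint. Let $D_0$ be the part of $D$ that lies outside all of these domains.

The segment between two points of $D_0$ can be diverted just outside the maximal domains that it meets, so as to stay in $\{f<\ell\}$. Hence $D_0$ lies in a single component $\mathcal C'$ of $\{f<\ell\}$. Since $O_\ell$ occurs, $\mathcal C'\subset B(2T)$.

Let $x\in(Z\cap D)\setminus D_0$. Then $x$ lies in a hole of one of the above islands, and so does its path to $\partial B(x,10b)$. This island has diameter at least $10b$. By Lemma 4(a), it is covered by the squares $Q^*$ with $Q$ bad. The horizontal segment of length $2d$ to the right of $x$ meets the island, and so meets one of these squares. By (6),
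$$|(Z\cap D)\setminus D_0|\le\sum_kN_k\cdot7b_k(7b_k+2d)\le CT^{1+\epsilon/2}\big(T^{(1+\epsilon/2)/\alpha}+d\big)\le T^{2-c}.$$
Together with Lemma 8, this shows that $|\mathcal C'|\ge v':=\theta\pi T^2-T^{2-c}$.

Consider the area of the set of points of $B(2T)$ whose component in $\{f<\ell\}$ is bounded and has area at least $v'$. Taking its expectation and using stationarity,
$$4\pi T^2\,\mathbb P\big(\mathcal C\text{ is bounded and }|\mathcal C|\ge v'\big)\ge\tfrac12v'\,\mathbb P(O_\ell).$$
Applying this with $T+T^{1-c/2}$ in place of $T$, we obtain, for some $c_2\in(0,c_1)$,
$$\mathbb P(D_T)\ge\exp\{-2\pi\tau T-T^{1-c_2}\}.\tag{13}$$

We turn to the upper bound. Tile the plane by squares of side $s/2$. By Lemma 8 and (4), the following two statements hold outside an event of negligible probability. Each tile $D$ that meets $B(T^2)$ satisfies $|Z\cap D|\le(\theta+CT^{-\eta/2})|D|$. Each level loop that surrounds the origin lies in $B(T^2)$.

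Suppose that these statements hold and that $D_T$ occurs. Let $\Gamma$ be the outer boundary of $\mathcal C$, so that $\mathcal C\subseteq Z\cap\mathrm{enc}(\Gamma)$. Every tile that meets $\mathrm{enc}(\Gamma)$ is contained in $\mathrm{enc}(\Gamma)\cup\Gamma^s$. If $\Lambda(\Gamma)\le10T$, it follows that
$$\theta\pi T^2\le(\theta+CT^{-\eta/2})\big(|\mathrm{enc}(\Gamma)|+20Ts\big).$$
Setting $T_-=T-Cs$ for a suitable $C$, we conclude that
$$\Lambda(\Gamma)>10T\qquad\text{or}\qquad|\mathrm{enc}(\Gamma)|\ge\pi T_-^2.\tag{14}$$
In either case $\Lambda(\Gamma)\ge2\pi T_-$, by Lemma 1(a). So (12) gives $\mathbb P(D_T)\le\exp\{-2\pi\tau T+T^{1-c}\}$. With (13) and the substitution $v=\theta\pi T^2$, this proves the first statement.

Finally, take $u=T^{1-c_2/2}$. By (12) and (13), with conditional probability at least $1-e^{-\sqrt T}$ given $D_T$, the alternative (14) holds and
$$\Lambda(\Gamma)\le2\pi T+u\le2\pi T_-+2u.$$
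The second case of (14) must then apply. Lemma 1(b), with $T_-$ and $2u$ in place of $T$ and $u$, gives the second statement. $\Box$

**Proof of Corollary 1.** Some island that meets $B(R)$ has diameter at least $t$ with probability at most $CR^2a_\ell(t/2-1)$. With probability tending to one, all such islands therefore have diameter $O(\log R)$. Similarly, $\mathbb P(\Delta_R\ge t)\le CR^2a_\ell(t-1)$. Taking the expected area of the set of points of $B(R)$ that are surrounded by a loop enclosing area at least $\pi T^2$, we also find that
$$\pi T^2\,\mathbb P(M_R\ge\pi T^2)\le\pi R^2\,\mathbb P(A_T).$$
Both upper bounds now follow from Theorem 1.

For the lower bounds, fix $\kappa\in(0,1)$. For $\Delta_R$, take $T=(2-\kappa)\tau^{-1}\log R$, and consider the event that defines $a_\ell(T)$. For $M_R$, take $T=(2-\kappa)(2\pi\tau)^{-1}\log R$, and consider the event $O_\ell$. In each case, by Theorem 1, (11) and Lemma 7, the corresponding event for $f_r$ at level $\ell+\delta$ has probability at least $R^{-2+\kappa/2}$.

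There are at least $cR^2/T^2$ independent translates of this event within $B(R/2)$. One of them thus occurs with probability tending to one. Since $\log R=O(T)$, Lemma 2(a) shows that $|f-f_r|\le\delta$ on $B(R)$ with probability tending to one. The translate then occurs for $f$ at level $\ell$. In the second case, the resulting level loop lies in $B(R)$, by the bound on the diameters of islands. Letting $\kappa\to0$ completes the proof. $\Box$
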